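\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K_n}
\newcommand{\kk}{\boldsymbol k_n}
\newcommand{\X}{\mathfrak X_n}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\db}{\bar\partial}

\title[Universality for fluctuations of linear statistics]{Universality for fluctuations of linear statistics: irregular droplets and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

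\begin{abstract}
We prove that the eigenvalue fluctuations of random normal matrices converge to the Gaussian free field without assuming any regularity of the boundary of the droplet $S$. The droplet must be connected, but it may have cusps, double points, points of vanishing density, hard walls or a fractal boundary. Every $C^1$ linear statistic is asymptotically normal, with variance $\frac14\int|\nabla f^S|^2dA$, where $f^S$ is the harmonic extension of $f$ from $S$.

We also prove the central limit theorem up to the edge for the determinantal processes of weighted polynomials in $\C^d$, for every smooth potential with positive definite real Hessian. The variance is of order $n^{d-1}$, and the edge contributes an average of $H^{1/2}$ norms over a family of circles that fibre $\partial S$. For this we show that the droplet of such a potential is a smoothly embedded ball whose exterior is foliated by holomorphic discs. The proofs use no asymptotics of the correlation kernel at the edge.
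\end{abstract}

\maketitle

\section{Introduction}

Let $Q:\C\to(-\infty,+\infty]$ be lower semicontinuous, finite on some open set, and such that
\begin{equation}\label{eq:growth}
\liminf_{|z|\to\infty}\frac{Q(z)}{\log|z|^2}>1 .
\end{equation}
In the \emph{random normal matrix} model with potential $Q$, the joint law of the eigenvalues is
\[
\frac1{Z_n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^ne^{-nQ(z_j)}\,dA(z_j).
\]
We write $dA=dx\,dy/\pi$ and $\Delta=\partial\db$. The value $Q=+\infty$ models a hard wall. The eigenvalues form a determinantal point process with correlation kernel
\begin{equation}\label{eq:kernel}
\K(z,w)=e^{-\frac n2(Q(z)+Q(w))}\sum_jp_j(z)\overline{p_j(w)},
\end{equation}
where $(p_j)$ is a basis of the space $\Pol_n$ of polynomials of degree $<n$, orthonormal in $L^2(e^{-nQ}dA)$. They accumulate on the \emph{droplet} $S=S_Q$, the support of the equilibrium measure $\sigma_Q$. For a suitable constant $c_Q$, the obstacle function
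\[
\check Q(z)=c_Q+\int\log|z-w|^2\,d\sigma_Q(w)
\]
satisfies $\check Q\ge Q$ on $S$ and $\check Q\le Q$ quasi-everywhere \cite{SaTo}.

We study the linear statistics $\X(f)=\sum_jf(z_j)$, whose variance is
\begin{equation}\label{eq:var}
\Var\X(f)=\frac12\iint|f(z)-f(w)|^2|\K(z,w)|^2\,dA(z)\,dA(w).
\end{equation}
The indicator function of a set $A$ gives the counting statistic $N_A^{(n)}$. When $f$ is supported in the bulk, only pairs of points at microscopic distance matter in \eqref{eq:var}. This leads to the Dirichlet integral for smooth $f$ \cite{AHM1,Be2}, and to the perimeter law of Marzo, Molag and Ortega-Cerd\`a \cite{MMO} for counting statistics.

The edge is harder, because correlations along $\partial S$ have long range. Let $f^S$ be the function that equals $f$ on $S$ and is its bounded harmonic extension off $S$. Rider and Vir\'ag \cite{RiVi} showed for $Q=|z|^2$ that the centered statistic is asymptotically normal with variance $\frac14\int|\nabla f^S|^2dA$. Ameur, Hedenmalm and Makarov \cite{AHM2} proved this for real analytic $Q$ with $\Delta Q>0$, when $\partial S$ is an analytic Jordan curve. Lebl\'e and Serfaty \cite{LeSe} and Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} treated all temperatures and finitely differentiable potentials. For test functions that reach the edge, they too need a smooth boundary and a positive density. The kernel asymptotics in \cite{HeWe,AmCr,MMO} likewise assume a smooth boundary. See \cite{BLS} for recent work on higher cumulants.

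However, even real analytic potentials produce cusps and double points \cite{Sakai,AKMW}. The local statistics are different at such points \cite{AKMW,KLY}, and different again at a hard wall \cite{CrWe}. Our first theorem says that none of this affects the global fluctuations.

\begin{theorem}\label{thm:plane}
Assume that $Q|_S$ is continuous and that $Q>\check Q$ outside $S$. Assume that $S$ is connected and is the closure of an open set $B$, with finitely many components, on which $Q$ is $C^2$ and $\Delta Q>0$. Let $f:\C\to\mathbb R$ be bounded and $C^1$. Then
\[
\lim_{n\to\infty}\Var\X(f)=\sigma^2(f):=\frac14\int_\C|\nabla f^S|^2\,dA,
\]
and for every $t\in\mathbb R$
\[
\lim_{n\to\infty}\mathbb E\exp\big(t(\X(f)-\mathbb E\X(f))\big)=e^{t^2\sigma^2(f)/2}.
\]
\end{theorem}

The boundary may even have positive area. The theorem applies in the following situations, among others.
\begin{itemize}
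\item $Q$ is real analytic and strictly subharmonic near $S$, and $S$ is connected and equals the predroplet $\{Q=\check Q\}$. By Sakai's regularity theorem \cite{Sakai} (see \cite{AKMW}) one can take $B=\mathring S$. All cusps and double points are allowed.
\item $Q=|z|^{2k}-2k^{-1/2}\Re z^k$. The droplet is a lemniscate whose $k$ petals meet at a zero of the density.
\item The one-component plasma in an arbitrary bounded domain $B$. Here $Q(z)$ is the average of $\log|z-w|^2$ over $w\in B$ when $z\in\overline B$, and $Q=+\infty$ elsewhere.
\end{itemize}
Connectedness cannot be dropped, since a gap in the droplet produces oscillating, non-Gaussian fluctuations \cite{ACC}.

We now turn to higher dimensions. Let $Q:\C^d\to\mathbb R$ be smooth and satisfy \eqref{eq:growth}. Let $dA$ be Lebesgue measure divided by $\pi^d$, and let $\Pol_n$ consist of the polynomials of total degree $<n$. Then \eqref{eq:kernel} defines a determinantal process of about $n^d/d!$ points. Now $\check Q$ is the largest plurisubharmonic minorant of $Q$ that is at most $\log|z|^2+\mathcal O(1)$ at infinity, and $S=\{Q=\check Q\}$. Berman \cite{Be1} proved that $\check Q$ is locally $C^{1,1}$ and that the points accumulate on $S$.

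In \cite{Be2} Berman proved a central limit theorem for test functions supported in the bulk, and left the edge as an open problem. Local scaling limits at the edge are studied in \cite{Molag}. To our knowledge, the limiting variance for test functions that reach the edge has not been found for any general class of potentials when $d\ge2$.

The role of the exterior conformal map is played by a family of holomorphic discs. Let $\T$ be the unit circle, $\mathbb D^*=\{|\zeta|>1\}\cup\{\infty\}$, and $\mathbb S$ the unit sphere of $\C^d$. We call the droplet \emph{ruled} if there are maps $z_a(\zeta)\in\C^d$, for $a\in\mathbb S$ and $|\zeta|\ge1$, with the following properties.
\begin{itemize}
\item[(R1)] $z_a(\zeta)=\varrho(a)a\zeta+v_a(\zeta)$, where $\varrho>0$ is smooth, and $v$ is smooth on $\mathbb S\times\overline{\mathbb D^*}$ and holomorphic in $\zeta\in\mathbb D^*$. Moreover $z_{e^{i\theta}a}(\zeta)=z_a(e^{i\theta}\zeta)$.
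\item[(R2)] $(a,r)\mapsto z_a(r)$ is a diffeomorphism of $\mathbb S\times[1,\infty)$ onto the closure of $\C^d\setminus S$, and it takes $\mathbb S\times\{1\}$ onto $\partial S$.
\item[(R3)] $\check Q\circ z_a$ is harmonic in $1<|\zeta|<\infty$.
\end{itemize}
The map $\varpi:z_a(\zeta)\mapsto[a]\in\mathbb P^{d-1}$ then fibres $\partial S$ by circles. We show in Lemma \ref{lem:ruled} that the restriction of $\frac i{2\pi}\partial\db Q$ to $\partial S$ equals $\varpi^*\omega_0$ for a symplectic form $\omega_0$ on $\mathbb P^{d-1}$. Let $\nu$ be the volume measure $\omega_0^{d-1}/(d-1)!$. Write $L=(\partial_j\db_kQ)$ for the Levi matrix on $S$, and $|\cdot|_L$ for the dual norm on $(0,1)$-forms.

\begin{theorem}\label{thm:higher}
Let $d\ge2$. Assume that $Q$ is smooth, strictly plurisubharmonic on $S$, and that $S$ is ruled. Let $f:\C^d\to\mathbb R$ be bounded and $C^1$, and let $\hat f_a(k)$ be the Fourier coefficients of $f\circ z_a$ on $\T$. Then
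\[
\lim_{n\to\infty}\frac{\Var\X(f)}{n^{d-1}}=\sigma^2(f):=\int_S|\db f|_L^2\det L\,dA+\int_{\mathbb P^{d-1}}\sum_{k\ge1}k|\hat f_a(k)|^2\,d\nu([a]).
\]
The moment generating function of $n^{(1-d)/2}(\X(f)-\mathbb E\X(f))$ converges to $e^{t^2\sigma^2(f)/2}$ for every $t\in\mathbb R$.
\end{theorem}

The geometric hypothesis holds for all convex potentials in the following sense. No symmetry or smallness is required.

\begin{theorem}\label{thm:convex}
Let $Q:\C^d\to\mathbb R$ be smooth, satisfy \eqref{eq:growth}, and have a positive definite real Hessian at every point. Then $S$ is a smoothly embedded closed ball, and it is ruled. In particular, Theorem \ref{thm:higher} applies to $Q$.
\end{theorem}

For example, take $Q=\sum_j(|z_j|^2-\tau_j\Re z_j^2)$ with $|\tau_j|<1$. The discs are $\zeta\mapsto(c_j\zeta+\tau_j\bar c_j/\zeta)_{j}$ with $\sum_j(1-\tau_j^2)|c_j|^2=1$. For $f=2\Re z_1$ the bulk and edge terms are $\frac1{d!}$ and $\frac{1+\tau_1}{d!(1-\tau_1)}$. Their sum agrees with the exact Gaussian law of the center of mass.

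For $d=1$, Theorem \ref{thm:convex} is a version of the theorem of Lewy and Stampacchia on concave obstacles \cite{LeSt}. Solving the homogeneous Monge--Amp\`ere equation by extremal discs is an idea of Lempert \cite{Lempert}; see also \cite{Donaldson,BCKR}. In physics, the edge of a higher-dimensional quantum Hall droplet is described by chiral fields that propagate along curves in the boundary \cite{KaNa}. The following consequence for counting statistics makes this precise in our setting. To leading order, two separated regions are correlated only through the circles that meet both.

\begin{corollary}\label{cor:count}
Under the hypotheses of Theorem \ref{thm:higher}, let $A_1,A_2$ be bounded Borel sets with disjoint closures. Assume that $z_a(\zeta)\notin\partial A_1\cup\partial A_2$ for almost every $(a,\zeta)\in\mathbb S\times\T$. Then
\[
\lim_{n\to\infty}\frac{\Cov(N^{(n)}_{A_1},N^{(n)}_{A_2})}{n^{d-1}}
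=-\int\!\!\iint_{\T^2}\frac{\mathbf 1_{A_1}(z_a(\zeta))\,\mathbf 1_{A_2}(z_a(\eta))}{4\pi^2|\zeta-\eta|^2}\,|d\zeta|\,|d\eta|\,d\nu([a]).
\]
The same holds for $d=1$ under the hypotheses of Theorem \ref{thm:plane}, if $\C\setminus S$ is connected and $\partial S$ is locally connected. In that case $z_a$ is the exterior conformal map and there is no integral over $a$.
\end{corollary}

For $d=1$ the integrand is the squared modulus of the Szeg\H o kernel. Thus a weak form of the asymptotics of Ameur and Cronvall \cite{AmCr} holds for every Jordan droplet covered by Theorem \ref{thm:plane}.

Both limit theorems come from one lemma. Let $\mathcal L$ be the space of bounded, locally Lipschitz, complex functions. In the setting of Theorem \ref{thm:plane}, we call $h\in\mathcal L$ \emph{exterior holomorphic} if it is holomorphic outside a compact subset of $B$. In the setting of Theorem \ref{thm:higher} we put $B=\mathring S$, and we require instead that $h(z_a(\zeta))$ be smooth on $\mathbb S\times\overline{\mathbb D^*}$ and holomorphic in $\zeta$. Put
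\[
D_B(f,g)=\int_B\langle\db f,\db g\rangle_L\det L\,dA .
\]
For $d=1$ this is $\int_B\db f\,\overline{\db g}\,dA$. Covariances of complex variables are taken conjugate linear in the second argument.

\begin{lemma}\label{lem:key}
Assume the hypotheses of Theorem \ref{thm:plane} or of Theorem \ref{thm:higher}. If $f\in\mathcal L$ and $h$ is exterior holomorphic, then
\[
\lim_{n\to\infty}n^{1-d}\Cov(\X(f),\X(h))=D_B(f,h).
\]
This remains true if the weight $e^{-nQ}$ is multiplied by $e^\psi$, with $\psi$ real, bounded and continuous.
\end{lemma}

The idea is simple. Bulk asymptotics bound the normalized variance of every $f$ from below by $D_B(f,f)$. H\"ormander's estimate shows that $h$ attains this bound. The excess is a nonnegative Hermitian form that vanishes at $h$, so $h$ is orthogonal to everything for that form. Complex conjugation then gives the covariances with $\bar h$, and the edge term appears without any analysis at the edge.

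Several ingredients are borrowed. H\"ormander's estimate is used for bulk fluctuations in \cite{Be2}. Splitting a test function into parts that are holomorphic and antiholomorphic outside the droplet is taken from \cite{AHM2}, where it is combined with Ward identities. Tilting the weight to reach the moment generating function is classical \cite{Johansson}. The a priori bound in Lemma \ref{lem:ext}(iii) is a known finite rank argument; compare \cite{BeOC}. Our method gives no rate of convergence and no expansion of the mean.

In Section \ref{sec:kernels} we collect the estimates on Bergman kernels that we need, and Section \ref{sec:harm} deals with the exterior of the droplet. Lemma \ref{lem:key} is proved in Section \ref{sec:key}. Theorems \ref{thm:plane}, \ref{thm:higher} and \ref{thm:convex} are proved in Sections \ref{sec:plane}, \ref{sec:higher} and \ref{sec:convex}.

\section{Correlation kernels and Hankel operators}\label{sec:kernels}

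We refer to the settings of Theorems \ref{thm:plane} and \ref{thm:higher} as the \emph{planar case} and the \emph{ruled case}. In both, $\check Q$ is plurisubharmonic, $\check Q=\log|z|^2+\mathcal O(1)$ at infinity, and $\check Q\le Q$ almost everywhere. Also $\check Q=Q$ on $B$. (In the planar case these are subharmonic functions on $B$ that agree almost everywhere.)

We extend $L$ to $\C^d$ as the density of the absolutely continuous part of $(\partial_j\db_k\check Q)$. For a $(0,1)$-form $\alpha$ we set
\[
|\alpha|_L=\sup\{|\alpha(\bar v)|:L(v,v)\le1\}\in[0,\infty].
\]

Fix a bounded continuous real function $\psi$, and let $W=e^{-nQ+\psi}$. From now on $\|\cdot\|$ is the norm of $L^2(W\,dA)$, $\Pi$ is the orthogonal projection onto $\Pol_n$, and $\kk$ is its kernel. We put $\K(z,w)=\kk(z,w)\sqrt{W(z)W(w)}$. This is the correlation kernel of the original process tilted by $e^{\X(\psi)}$. We always take $n$ large, and constants may depend on $\psi$.

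Define the Hankel operator $H_fP=(1-\Pi)(fP)$ on $\Pol_n$. The normalized covariance $V_n(f,g)=n^{1-d}\Cov(\X(f),\X(g))$ of the tilted process satisfies
\begin{equation}\label{eq:V}
\begin{split}
n^{d-1}V_n(f,g)&=\operatorname{Tr}(H_g^*H_f)\\
&=\frac12\iint(f(z)-f(w))\overline{(g(z)-g(w))}\,|\K(z,w)|^2dA(z)\,dA(w).
\end{split}
\end{equation}
We abbreviate $V_n(f)=V_n(f,f)$, and similarly for other forms. Note that
\begin{equation}\label{eq:real}
V_n(f,h+\bar h)=2\Re V_n(f,h)\qquad\text{for real }f.
\end{equation}

\begin{lemma}\label{lem:clt}
Let $f$ be real, bounded and continuous. Suppose that $V_n(f)\to\sigma^2$ for every $\psi$. Then, for the original process, the moment generating function of $n^{(1-d)/2}(\X(f)-\mathbb E\X(f))$ tends to $e^{t^2\sigma^2/2}$.
\end{lemma}

\begin{proof}
Let $\Lambda_n(t)$ be the logarithm of this function. Then $\Lambda_n(0)=\Lambda_n'(0)=0$, and $\Lambda_n''(t)$ is $V_n(f)$ computed with $\psi=tn^{(1-d)/2}f$.

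The quantity $\operatorname{Tr}(H_f^*H_f)$ is the squared Hilbert--Schmidt norm of multiplication by $f$, as a map from $\Pol_n$ to $L^2/\Pol_n$. The tilt changes the norm on each of these spaces by a factor of at most $e^{\|\psi\|_\infty/2}$. So it changes $V_n(f)$ by a factor of at most $e^{2\|\psi\|_\infty}$. Hence $\Lambda_n''$ is locally uniformly bounded. It tends to $\sigma^2$, by hypothesis if $d=1$ and because $\|\psi\|_\infty\to0$ if $d\ge2$. Now integrate twice.
\end{proof}

We use H\"ormander's estimate in the form due to Demailly \cite{Demailly}. Let $\Phi$ be plurisubharmonic on $\C^d$, let $\Theta$ be the absolutely continuous part of its Levi form, and let $\alpha$ be a $\db$-closed $(0,1)$-form in $L^2_{\rm loc}$. Then $\db v=\alpha$ has a solution with
\[
\int|v|^2e^{-\Phi}dA\le\int|\alpha|_\Theta^2\,e^{-\Phi}dA,
\]
provided the right side is finite.

Put $\vartheta=\psi+d\log(1+|z|^2)-c_0$. By \eqref{eq:growth} we can fix $c_0$ so that $\vartheta\le n(Q-\check Q)-1$ almost everywhere, for all large $n$. In particular $\vartheta\le-1$ on $B$.

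\begin{lemma}\label{lem:horm}
Let $\chi\in C_c^\infty(B)$ satisfy $\vartheta\le\chi\le0$ on $B$. There is a constant $C_\chi$ such that, for large $n$, every locally Lipschitz $F$ with $F=\mathcal O(|z|^{n-1})$ at infinity satisfies
\[
\|(1-\Pi)F\|^2\le\frac1{n-C_\chi}\int|\db F|_L^2\,e^{-n\check Q+\psi+\chi-\vartheta}\,dA .
\]
\end{lemma}

\begin{proof}
Let
\[
\Phi=n\check Q-\psi-\chi+\vartheta=n\check Q+d\log(1+|z|^2)-c_0-\chi .
\]
Since $L$ is positive definite on the support of $\chi$, the function $\Phi$ is plurisubharmonic and $\Theta\ge(n-C_\chi)L$. Solve $\db v=\db F$. The entire function $F-v$ is square integrable near infinity against $e^{-\Phi}\asymp|z|^{-2n-2d}$, so it lies in $\Pol_n$. Finally $W\le e^{-\Phi}$, because $\vartheta-\chi\le n(Q-\check Q)$ both on and off $B$.
\end{proof}

We also use the standard submean inequality for holomorphic $F$,
\begin{equation}\label{eq:submean}
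|F(z)|^2W(z)\le Cn^d\int_{|z'-z|<n^{-1/2}}|F|^2\,W\,dA .
\end{equation}
It holds locally uniformly in any open set where $Q$ is $C^2$, and gives $\K(z,z)\le Cn^d$ there.

For $w\in B$ write
\[
Q(z)=Q(w)+2\Re q(z)+L(w)(z-w,z-w)+o(|z-w|^2),
\]
where $q$ is a holomorphic polynomial with $q(w)=0$. Introduce the local coordinate $\xi$ by $z=w+T\xi/\sqrt n$, where $T$ is linear and $L(w)(T\xi,T\xi)=|\xi|^2$. The next lemma is the usual bulk universality \cite{Be2}. We include the proof because our hypotheses outside $B$ are weak.

\begin{lemma}\label{lem:bulk}
For every $w\in B$ we have $n^{-d}\K(w,w)\to\det L(w)$, and
\[
G_n(\xi):=e^{-nq(z)}\,\kk(z,w)/\kk(w,w)\to1
\]
locally uniformly in $\xi$. In particular $|\K(z,w)|^2/\K(w,w)^2\to e^{-|\xi|^2}$.
\end{lemma}

\begin{proof}
The minimum of $\|P\|^2$ over $P\in\Pol_n$ with $P(w)=1$ equals $1/\kk(w,w)$, and it is attained at $\kk(\cdot,w)/\kk(w,w)$. Put $\gamma_n=W(w)/(n^d\det L(w))$. Since $G_n(0)=1$, for each $R$ this minimum is at least
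\[
(1-o(1))\,\gamma_n\int_{|\xi|<R}\big(1+|G_n-1|^2\big)e^{-|\xi|^2}dA(\xi).
\]

For the upper bound, let $\eta$ be a fixed cutoff with small support and $\eta=1$ near $w$, and let $F=\eta e^{nq}$. Then $\|F\|^2\sim\gamma_n$. Lemma \ref{lem:horm} with $\chi=0$ gives $\|F-\Pi F\|^2\le e^{-cn}\gamma_n$, and then $\Pi F(w)\to1$ by \eqref{eq:submean}. So the minimum is at most $(1+o(1))\gamma_n$. Comparing the two bounds for large $R$ gives the claims.
\end{proof}

\section{Harmonic extensions and the exterior of the droplet}\label{sec:harm}

Consider first the planar case. Let $B_1,\dots,B_p$ be the components of $B$. Exhaust each $B_i$ by an increasing sequence of compact sets $K_i^j$, each the closure of a smoothly bounded connected open set. Put $K^j=\bigcup_iK^j_i$. Then
\[
\delta_j:=\max_i\max_{z\in\overline{B_i}}\dist(z,K^j_i)\to0 .
\]

\begin{lemma}\label{lem:beurling}
Let $\varphi\in C(S)$, $M\in\mathbb R$ and $\varepsilon>0$. The following holds for all large $j$. If $v$ is upper semicontinuous, subharmonic off $K^j$, at most $M$ within distance $1$ of $S$, and at most $\varphi$ on $K^j$, then $v\le\varphi+\varepsilon$ on $S$.
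\end{lemma}

\begin{proof}
Choose $r$ so small that $\varphi$ varies by less than $\varepsilon/2$ over distances up to $r$, and that each $K_i^1$ has diameter greater than $2r$. Let $z\in S\setminus K^j$. By Beurling's projection theorem \cite{GaMa}, the harmonic measure of the circle $\partial D(z,r)$ in $D(z,r)\setminus K^j$, seen from $z$, is at most $C(\delta_j/r)^{1/2}$. Now apply the two-constants theorem.
\end{proof}

In the plane write $D(f,g)=\int_\C\db f\,\overline{\db g}\,dA$, so that $D(f)=\frac14\int|\nabla f|^2dA$ for real $f$. Since $S$ is a continuum, $f^S$ is continuous on the Riemann sphere.

\begin{lemma}\label{lem:approx}
Let $f\in C_c^\infty(\C)$ be real. There are exterior holomorphic functions $h_j$, smooth off $\partial K^j$, such that $g_j=h_j+\bar h_j$ satisfies $g_j\to f^S$ uniformly and $D(g_j-f^S)\to0$. Moreover $D(f^S)\le D(f)$.
\end{lemma}

\begin{proof}
Consider the real Lipschitz functions $g$ on the sphere such that $g-f$ is constant on each $K_i^j$ and zero on $K_1^j$. Let $g_j$ minimize $D$ in this class, and let $c_i^j$ be its constants. The minimizer exists: one solves the Dirichlet problem off $K^j$ and then minimizes over the constants.

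The classes are affine, decrease with $j$, and contain $f$. So $D(g_j)\le D(f)$, and $D(g_k-g_j)=D(g_k)-D(g_j)$ for $k\ge j$. Hence $\nabla g_j$ converges in $L^2$.

By minimality, $g_j$ is $D$-orthogonal to every smooth function that is constant near each $K^j_i$. So the measure $\Delta g_j$ has total mass zero on each $K_i^j$. A closed curve in $\C\setminus K^j$ has constant winding number on each of these connected sets. Therefore $g_j$ has a single-valued harmonic conjugate $\tilde g_j$ off $K^j$, which is bounded and smooth up to $\partial K^j$. Extend it smoothly to $K^j$, and set $h_j=\frac12(g_j+i\tilde g_j)$.

Suppose that $\overline{B_i}$ and $\overline{B_l}$ share a point. There is $r_0>0$ such that every circle about this point with radius $r\in(\delta_j,r_0)$ meets both $K^j_i$ and $K^j_l$. On such a circle
\[
|c_i^j-c_l^j|^2\le2\pi r\oint|\nabla(g_j-f)|^2\,ds .
\]
Dividing by $r$ and integrating gives $|c_i^j-c_l^j|^2\log(r_0/\delta_j)\le CD(f)$. As $S$ is connected and $c_1^j=0$, all $c_i^j$ tend to zero.

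Lemma \ref{lem:beurling}, applied to $\pm g_j-\max_i|c_i^j|$, now shows that $g_j\to f$ uniformly on $S$. By the maximum principle $g_j\to f^S$ uniformly. This identifies the limit of $\nabla g_j$.
\end{proof}

Consider next the ruled case, and put $\omega=\frac i{2\pi}\partial\db\check Q$.

\begin{lemma}\label{lem:ruled}
In the ruled case the following hold.
\begin{itemize}
\item[(i)] $Q-\check Q\ge c\dist(\cdot,S)^2$ near $S$, for some $c>0$.
\item[(ii)] There is a symplectic form $\omega_0$ on $\mathbb P^{d-1}$ with $\omega=\varpi^*\omega_0$ outside $S$. The restriction of $\frac i{2\pi}\partial\db Q$ to $\partial S$ is also $\varpi^*\omega_0$.
\item[(iii)] If $h$ is exterior holomorphic, then $|\db h|_L$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
By (R3), $\check Q\circ z_a-\log|\zeta|^2$ is the Poisson integral of $Q\circ z_a|_\T$. So $\check Q$ is smooth on the closed exterior of $S$. Since $\check Q$ is $C^1$, the nonnegative function $Q-\check Q$ has zero gradient on $\partial S$. At a point of $\partial S$ its Laplacian along the disc equals that of $Q$, which is positive. So its second normal derivative from outside is positive, which gives (i).

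Outside $S$ the form $\omega$ is nonnegative and vanishes on each disc. Hence the tangent lines of the discs lie in its kernel. Since $\omega$ is closed, it is the pullback of a form $\omega_0$ under $\varpi$. The restrictions of $\omega$ to $\partial S$ from the two sides agree, because both equal the exterior derivative of the restriction of the continuous form $\frac i{2\pi}\db\check Q$. Seen from inside, this is the restriction of a symplectic form to a hypersurface, so it has rank $2d-2$. Thus $\omega_0$ is nondegenerate, which gives (ii).

For (iii) we use $t=1/\zeta$ and the map
\[
(a,t)\mapsto[\,t:\varrho(a)a+t\,v_a(1/t)\,]\in\mathbb P^d .
\]
Modulo the circle action, it is the identity of $\mathbb P^{d-1}$ at $t=0$, and the discs cross the hyperplane at infinity transversally. Together with (R2), this shows that it identifies a closed disc bundle over $\mathbb P^{d-1}$ diffeomorphically with $\mathbb P^d\setminus B$.

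So $h$ and $\varpi^*\omega_0$ extend smoothly to this compact manifold. The latter is a nonnegative $(1,1)$-form whose kernel is exactly the tangent line of the disc, and $\db h$ vanishes on that line. By compactness $|\db h|_L$ is bounded off $B$. On $B$ it is bounded because $L$ is uniformly positive definite there.
\end{proof}

In both cases we define
\[
b_n(z)=n^{-d}\kk(z,z)e^{-n\check Q(z)},\qquad
dm_n=\tfrac12n^{1-d}|z-w|^2|\K(z,w)|^2dA(z)\,dA(w).
\]

\begin{lemma}\label{lem:ext}
Let $U$ be a bounded open neighborhood of $S$.
\begin{itemize}
\item[(i)] In the ruled case, $b_n\le C/(1+|z|^2)$ everywhere and $b_n\to0$ outside $S$.
\item[(ii)] In both cases, $\int_{U^c}(1+|z|^2)\K(z,z)\,dA=\mathcal O(e^{-cn})$ for some $c>0$.
\item[(iii)] In both cases, the measures $m_n$ have bounded mass, and their mass outside $U\times U$ tends to zero. For $F\in\mathcal L$ we have $\limsup V_n(F)\le C\operatorname{Lip}(F|_U)^2$.
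\end{itemize}
\end{lemma}

\begin{proof}
Let $P\in\Pol_n$ with $\|P\|=1$. Recall that $\kk(z,z)$ is the supremum of $|P(z)|^2$ over such $P$.

(i) The function $|P|^2e^{-(n-1)\check Q}$ is at most $Cn^d$ on $S$, by \eqref{eq:submean}. It is bounded and subharmonic on each disc, so the same bound holds everywhere. This gives the first claim. Integrating \eqref{eq:submean} along the smooth curve $z_a(\T)$ shows that the mean of this function over the curve is at most $Cn^{d-1/2}$. Poisson's inequality then gives $b_n(z)=\mathcal O(n^{-1/2})$ for each $z\notin S$.

(ii) We claim that $\K(z,z)\le C_\varepsilon n^de^{n\varepsilon}e^{-n(Q-\check Q)(z)}$ for each $\varepsilon>0$. In the ruled case this follows from (i).

In the planar case, \eqref{eq:submean} gives constants $C_j$ such that $v=\frac1n\log(|P|^2/C_jn)$ is at most $Q$ on $K^j$. The function $v$ is subharmonic, grows at most like $\log|z|^2$, and is at most $\max_SQ$ on a fixed disc in $K^1$. So it has a local upper bound that does not depend on $P$, $n$ or $j$. Fix $j$ large. Lemma \ref{lem:beurling} gives $v\le Q+\varepsilon$ on $S$, and the principle of domination \cite{SaTo} gives $v\le\check Q+\varepsilon$ everywhere. This proves the claim.

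Now (ii) follows, since $Q-\check Q\ge c\log(2+|z|^2)$ off $U$ by lower semicontinuity and \eqref{eq:growth}.

(iii) The Hankel operator of a coordinate function vanishes on $\Pol_{n-1}$, so it has rank $\mathcal O(n^{d-1})$. Its operator norm is bounded, by (ii). By \eqref{eq:V}, $m_n$ has bounded mass. By (ii) and the identity $\int|\K(z,w)|^2dA(w)=\K(z,z)$, the pairs outside $U\times U$ contribute $o(1)$, both to $m_n$ and to the double integral for $V_n(F)$. The last claim follows.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

\begin{lemma}\label{lem:lower}
For every $F\in\mathcal L$ we have $\liminf V_n(F)\ge D_B(F)$.
\end{lemma}

\begin{proof}
Let $\kappa_w=\kk(\cdot,w)/\kk(w,w)^{1/2}$. Computing the trace with the reproducing kernel gives
\[
V_n(F)=\int n^{-d}\K(w,w)\cdot n\|H_F\kappa_w\|^2\,dA(w).
\]
Let $w\in B$ be a point where $F$ is differentiable. In the local coordinate of Lemma \ref{lem:bulk},
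\[
F_n(\xi):=\sqrt n\,(F(z)-F(w))\to\sum_j(\alpha_j\xi_j+\beta_j\bar\xi_j)
\]
locally uniformly, where $|\beta|=|\db F(w)|_L$.

The number $\|H_F\kappa_w\|$ is the distance from $(F-F(w))\kappa_w$ to $\Pol_n$. It can only decrease if we restrict to the ball $|\xi|<R$ and allow all holomorphic functions $G$ on that ball. Thus
\[
n\|H_F\kappa_w\|^2\ge(1-o(1))\inf_G\int_{|\xi|<R}|F_nG_n-G|^2e^{-|\xi|^2}dA(\xi).
\]
We have $G_n\to1$, and each $\bar\xi_j$ is orthogonal to the holomorphic functions on the ball. So the right side tends to $\int_{|\xi|<R}|\sum_j\beta_j\bar\xi_j|^2e^{-|\xi|^2}dA$, which tends to $|\beta|^2$ as $R\to\infty$. We conclude by Rademacher's theorem, Lemma \ref{lem:bulk} and Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:upper}
If $h$ is exterior holomorphic, then $\limsup V_n(h)\le D_B(h)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:horm} to $F=hp_j$, where $(p_j)$ is an orthonormal basis of $\Pol_n$, and sum over $j$. This gives
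\[
V_n(h)\le\frac n{n-C_\chi}\int|\db h|_L^2\,b_n\,e^{\psi+\chi-\vartheta}\,dA .
\]
On $B$ we have $b_ne^\psi\to\det L$. In the planar case the integrand is supported in a compact subset of $B$ and is uniformly bounded. In the ruled case it is $\mathcal O((1+|z|^2)^{-d-1})$ and tends to zero almost everywhere off $B$, by Lemmas \ref{lem:ruled}(iii) and \ref{lem:ext}(i). By dominated convergence,
\[
\limsup V_n(h)\le\int_B|\db h|_L^2\,e^{\chi-\vartheta}\det L\,dA .
\]
Finally let $\chi\to\vartheta$ pointwise on $B$, keeping $\vartheta\le\chi\le0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Put $E_n=V_n-D_B$. The sequences $E_n(f)$ and $E_n(f,h)$ are bounded, by Lemma \ref{lem:ext}(iii). The two lemmas above give $E_n(h)\to0$. Let $e$ be a limit point of $E_n(f,h)$. Lemma \ref{lem:lower} applied to $h+tf$ gives
\[
2\Re(te)+C|t|^2\ge0\qquad\text{for all }t\in\C .
\]
Hence $e=0$.
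\end{proof}

\section{Proof of the planar theorem: a closability result}\label{sec:plane}

Let $h$ be exterior holomorphic and $g=h+\bar h$. Then $D_B(g,h)=D(g,h)$, and Stokes' theorem on the sphere gives $D(g,\bar h)=\overline{D(g,h)}$. So Lemma \ref{lem:key} and \eqref{eq:real} yield
\begin{equation}\label{eq:harmonic}
V_n(g)\to2\Re D(g,h)=D(g).
\end{equation}
It remains to pass to the limit along the sequence of Lemma \ref{lem:approx}. The gradients of these functions need not converge uniformly near $\partial S$, so we need a better continuity estimate than Lemma \ref{lem:ext}(iii).

It suffices to prove the convergence of $V_n(f)$ along any subsequence for which $m_n$ converges weakly. Fix such a subsequence. The limit $m$ is a finite measure on $S\times S$. Let $\lambda$ be its restriction to the diagonal, viewed as a measure on $S$. For $F\in\mathcal L$ put
\[
J(F)=\iint_{z\ne w}\frac{|F(z)-F(w)|^2}{|z-w|^2}\,dm,\qquad
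\ell_F(z)=\limsup_{z',z''\to z}\frac{|F(z')-F(z'')|}{|z'-z''|}.
\]
The squared difference quotient is lower semicontinuous if it is set to $0$ on the diagonal, and upper semicontinuous if it is set to $\ell_F^2$ there. Hence
\begin{equation}\label{eq:sandwich}
J(F)\le\liminf V_n(F),\qquad\limsup V_n(F)\le J(F)+\int\ell_F^2\,d\lambda .
\end{equation}

\begin{lemma}\label{lem:diag}
There is an absolute constant $C$ such that $\lambda\le C\,dA$.
\end{lemma}

\begin{proof}
We show that, for all sufficiently small $r$ depending on $z_0$,
\[
\lambda(D(z_0,r))\le Cr^2\quad(z_0\in B),\qquad
\lambda(D(z_0,r)\setminus B)\le Cr^2\quad(z_0\in S\setminus B).
\]
The lemma then follows from the differentiation theorem for measures \cite[Chapter 2]{Mattila}, applied to the restrictions of $\lambda$ to $B$ and to $S\setminus B$.

Let $z_0\in B$. Fix $\eta\in C_c^\infty(\C)$ with $\eta(\xi)=\xi$ for $|\xi|\le1$, and put $h(z)=r\eta((z-z_0)/r)$. For small $r$ this function is exterior holomorphic, so
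\[
m_n\big(D(z_0,r)\times D(z_0,r)\big)\le V_n(h)\to r^2D(\eta).
\]
This gives the first bound.

Next let $h$ be any smooth exterior holomorphic function. Let $K\subset B$ be compact, with $h$ holomorphic off $K$. By Lemma \ref{lem:key} and Stokes' theorem,
\[
V_n(h)\to D(h)=\frac12\int_\C\big(|\partial h|^2+|\db h|^2\big)\,dA .
\]
We bound the double integral in \eqref{eq:V} from below on two disjoint regions. By Lemma \ref{lem:bulk} and Fatou's lemma, the pairs with $w\in K$ contribute in the limit at least
\[
\frac12\int_K\int_\C|\partial h(w)\xi+\db h(w)\bar\xi|^2e^{-|\xi|^2}dA(\xi)\,dA(w)=\frac12\int_K\big(|\partial h|^2+|\db h|^2\big)\,dA .
\]
On the open set $K^c\times K^c$ the difference quotient of $h$ extends continuously to the diagonal. So these pairs contribute in the limit at least $\int_{S\setminus B}|h'|^2d\lambda$. Letting $K$ increase to $B$, we obtain
\begin{equation}\label{eq:carleson}
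\int_{S\setminus B}|h'|^2\,d\lambda\le\frac12\int_{\C\setminus B}|h'|^2\,dA .
\end{equation}
The values of $h$ in $B$ no longer appear.

Now let $z_0\in S\setminus B$. It lies in the closure of a component of $B$. So for small $r$ there is a simple polygonal arc $\gamma\subset B$ that lies in the annulus $2r\le|z-z_0|\le4r$ and joins its two boundary circles. Let $\phi$ map the complement of $\gamma$ in the sphere conformally onto the unit disc, with $\phi(z_0)=0$.

Let $b$ be the outer endpoint of $\gamma$. Koebe's one-quarter theorem in the coordinate $r/(z-b)$ gives $|\phi'(z_0)|\ge1/(48r)$. The distortion theorem in $D(z_0,2r)$ then gives $|\phi'|\ge c/r$ on $D(z_0,r)$.

Apply \eqref{eq:carleson} to the product of $\phi$ with a cutoff that vanishes near $\gamma$ and equals $1$ off a compact subset of $B$. The right side is at most $\frac12$, since $\phi$ is univalent with values in the unit disc. This gives the second bound.
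\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
First let $f\in C_c^\infty(\C)$, and let $g_j$ be as in Lemma \ref{lem:approx}. By \eqref{eq:harmonic} and \eqref{eq:sandwich}, $J(g_k-g_j)\le D(g_k-g_j)$. Since $g_k\to f$ at every point of $S$, Fatou's lemma gives
\[
J(f-g_j)\le D(f^S-g_j).
\]
Off the null set $\partial K^j$ we have $\ell_{f-g_j}=|\nabla(f-g_j)|$. Also $\nabla f=\nabla f^S$ almost everywhere on $S$, because the Sobolev function $f-f^S$ vanishes there. So \eqref{eq:sandwich} and Lemma \ref{lem:diag} give
\[
\limsup_nV_n(f-g_j)\le C\,D(f^S-g_j).
\]
The right side tends to zero as $j\to\infty$. Since $V_n^{1/2}$ is a seminorm and $V_n(g_j)\to D(g_j)$, we get $V_n(f)\to D(f^S)$.

For general $f$, we may first multiply by a cutoff equal to $1$ near $S$, by Lemma \ref{lem:ext}(iii). We then approximate in $C^1$ by smooth functions. This is justified by Lemma \ref{lem:ext}(iii) on one side and by the inequality $D(f^S)\le D(f)$ on the other. The limit does not depend on $\psi$, so Lemma \ref{lem:clt} finishes the proof.
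\end{proof}

\section{Proof of the theorem in higher dimensions}\label{sec:higher}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
By Lemma \ref{lem:ext}(iii) and the continuity of $\sigma^2$ in $C^1$, we may assume that $f$ is smooth. Define $h$ on the closed exterior of $S$ by
\[
h(z_a(\zeta))=\tfrac12\hat f_a(0)+\sum_{k\ge1}\hat f_a(-k)\zeta^{-k}.
\]
This is consistent with the symmetry in (R1), and $h+\bar h=f$ on $\partial S$. Extend $h$ to $S$ with real part $f/2$ and any smooth imaginary part. Then $h$ is exterior holomorphic, and $F=f-h-\bar h\in\mathcal L$ vanishes on $S$.

By Lemmas \ref{lem:ruled}(i) and \ref{lem:ext},
\[
V_n(F)\le n^{1-d}\int|F|^2\K(z,z)\,dA\le Cn\int_0^\infty s^2e^{-cns^2}ds+o(1)\to0 .
\]
Therefore Lemma \ref{lem:key} and \eqref{eq:real} give
\[
\lim V_n(f)=\lim V_n(f,h+\bar h)=2\Re D_B(f,h)=D_B(f)+D_B(h)-D_B(\bar h).
\]
In the last step we used that $f=h+\bar h$ on $B$.

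In terms of differential forms, $D_B(h)=\int_S\frac i{2\pi}\partial\bar h\wedge\db h\wedge\frac{\omega^{d-1}}{(d-1)!}$. By Stokes' theorem and Lemma \ref{lem:ruled}(ii),
\begin{align*}
D_B(h)-D_B(\bar h)&=\int_S\frac i{2\pi}\,d\bar h\wedge dh\wedge\frac{\omega^{d-1}}{(d-1)!}\\
&=\int_{\mathbb P^{d-1}}\Big(\frac i{2\pi}\oint_{z_a(\T)}\bar h\,dh\Big)\,d\nu([a]).
\end{align*}
Here $\T$ is traversed counterclockwise, since increasing $|\zeta|$ points out of $S$. The inner integral equals $\sum_{k\ge1}k|\hat f_a(k)|^2$. This proves the formula for the variance, and Lemma \ref{lem:clt} gives the rest.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
For a real function $u$ on $\T$, Douglas' formula states that
\[
\sum_{k\ge1}k|\hat u(k)|^2=\frac12\iint_{\T^2}\frac{|u(\zeta)-u(\eta)|^2}{4\pi^2|\zeta-\eta|^2}\,|d\zeta|\,|d\eta| .
\]
In the planar case the exterior conformal map $z_a$ is continuous up to $\T$, and for $u=f\circ z_a$ the left side equals $\frac14\int_{\C\setminus S}|\nabla f^S|^2dA$.

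Polarize the variance formula with two real functions $f_1,f_2\in C^1_c$ that have disjoint supports. The bulk term vanishes, and we get the asserted limit with $f_i$ in place of $\mathbf 1_{A_i}$. For such functions the covariance is $-\iint f_1(z)f_2(w)|\K(z,w)|^2dA\,dA$, which is monotone in $f_1,f_2\ge0$. So we may approximate $\mathbf 1_{A_i}$ from above and below.
\end{proof}

\section{Proof of the theorem on convex potentials}\label{sec:convex}

We first reduce to a potential whose Hessian is bounded above and below by positive constants. Let $\chi$ be a cutoff equal to $1$ for $|z|\le2R$. Let $g$ be smooth and convex with bounded Hessian, zero for $|z|\le R$, and uniformly convex for $|z|\ge2R$. For large $M$, the potential $\chi Q+Mg$ has the required bounds, and it equals $Q$ for $|z|\le R$.

By convexity, both potentials are at least $c|z|-C$, with constants independent of large $R$. Every competitor in either obstacle problem is at most $\max_{|z|\le1}Q+\log^+|z|^2$. If $R$ is large, this is less than $c|z|-C$ for $|z|\ge R$. So the two potentials have the same $\check Q$ and the same $S$.

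Write $x\cdot y=\sum_jx_jy_j$, without conjugation. We now have
\begin{equation}\label{eq:convex}
\begin{gathered}
Q(x')\ge Q(x)+2\Re\,\partial Q(x)\cdot(x'-x),\\
\Re\,(\partial Q(x)-\partial Q(x'))\cdot(x-x')\ge c|x-x'|^2 .
\end{gathered}
\end{equation}
Let $\mathcal H^s$ be the space of $\C^d$-valued functions in the Sobolev space $H^s(\T)$ whose Fourier series contain only the powers $\zeta^{-k}$ with $k\ge0$. For $a\in\C^d$, let $x_a$ be the unique minimizer of the uniformly convex functional
\[
\int_\T Q(x(\zeta))\,|d\zeta|,\qquad x\in a\zeta+\mathcal H^0 .
\]
The Euler--Lagrange equation says that $y_a:=\partial Q(x_a)$ belongs to $\zeta^{-1}\mathcal H^0$. We extend $x_a$ and $y_a$ holomorphically to $|\zeta|>1$, and write $y_a=b(a)/\zeta+\mathcal O(\zeta^{-2})$. By uniqueness,
\begin{equation}\label{eq:equiv}
x_{e^{i\theta}a}(\zeta)=x_a(e^{i\theta}\zeta).
\end{equation}

\begin{lemma}\label{lem:discs}
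The functions $x_a(\zeta)-a\zeta$ and $\zeta y_a(\zeta)$ are smooth on $\C^d\times\overline{\mathbb D^*}$. The function $\tau(a)=a\cdot b(a)$ is real and invariant under $a\mapsto e^{i\theta}a$. Along each open ray from the origin it increases from $0$ to $\infty$ with positive derivative.
\end{lemma}

\begin{proof}
Use normalized measure on $\T$. The mean of $(x_a-x_{a'})\cdot(y_a-y_{a'})$ is its value at infinity. So by \eqref{eq:convex},
\begin{equation}\label{eq:mono}
c\|x_a-x_{a'}\|_{L^2}^2\le\Re\,(a-a')\cdot(b(a)-b(a'))\le C|a-a'|\,\|x_a-x_{a'}\|_{L^2}.
\end{equation}
Thus $a\mapsto x_a$ is Lipschitz into $L^2$. By \eqref{eq:equiv}, $x_a\in H^1(\T)$.

Let $\mathsf p$ be the orthogonal projection onto $\mathcal H^0$, so that the Euler--Lagrange equation reads $\mathsf p\nabla Q(x_a)=0$. Let $M$ be the real Hessian of $Q$ along $x_a$. The real linear operator $T_Mv=\mathsf p(Mv)$ is coercive on $\mathcal H^0$.

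Suppose that $x_a\in H^s$ for an integer $s\ge1$, so that $M\in H^s$. By the Leibniz rule and Sobolev's inequality,
\[
\|[\partial_\theta^s,M]v\|_{L^2}\le\varepsilon\|v\|_{H^s}+C_\varepsilon\|v\|_{L^2}.
\]
Hence $\|v\|_{H^s}\le C\|T_Mv\|_{H^s}$ for $v\in\mathcal H^s$, uniformly along the segment from $M$ to the identity. By the continuity method, $T_M$ is invertible on $\mathcal H^s$.

Differentiating the Euler--Lagrange equation gives $T_M\partial_\theta(x_a-a\zeta)=-\mathsf p(M(ia\zeta))$. So $x_a\in H^{s+1}$, and by induction $x_a$ is smooth. The implicit function theorem in each $\mathcal H^s$ gives smooth dependence on $a$.

We have $\tau(a)=\frac1{2\pi i}\oint y_a\cdot dx_a$. This is invariant by \eqref{eq:equiv}. It is real because $2\Re(y_a\cdot dx_a)=d(Q\circ x_a)$ on $\T$. Finally $b(0)=0$, since $x_0$ is the constant minimum point of $Q$. By \eqref{eq:mono} and $\|x_a-x_{a'}\|_{L^2}\ge|a-a'|$, the function $t\mapsto\Re\,a\cdot b(ta)$ has derivative at least $c|a|^2$. Since $\tau(ta)=t\Re\,a\cdot b(ta)$, the last claim follows.
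\end{proof}

So $\Sigma=\{\tau=1\}$ is a smooth hypersurface $\{\varrho(e)e:e\in\mathbb S\}$, with $\varrho$ invariant under the circle action. Since $y_a\cdot x_a'=\tau(a)/\zeta+\mathcal O(\zeta^{-2})$, there is a holomorphic function $q_a$ on $\mathbb D^*$ such that
\[
q_a'=y_a\cdot x_a'-\tau(a)/\zeta,\qquad 2\Re q_a=Q\circ x_a\ \text{ on }\T .
\]

\begin{lemma}\label{lem:leaves}
If $\tau(a)\le1$, then $x_a(\T)\subset S$. If $\tau(a)=1$ and $1<|\zeta|<\infty$, then $x_a(\zeta)\notin S$ and
\[
\check Q(x_a(\zeta))=2\Re q_a(\zeta)+\log|\zeta|^2 .
\]
\end{lemma}

\begin{proof}
We drop the index $a$ and assume $\tau\le1$. Define
\begin{gather*}
A(z,\zeta)=q(\zeta)+(z-x(\zeta))\cdot y(\zeta),\\
\mu(z,r)=\max_{|\zeta|=r}2\Re A(z,\zeta)+\tau\log r^2,\qquad u(z)=\inf_{r>1}\mu(z,r).
\end{gather*}
The function $\mu(z,e^{\Re s})$ is plurisubharmonic in $(z,s)$ for $\Re s>0$, and it does not depend on $\Im s$. So $\mu$ is convex in $\log r$. By Kiselman's minimum principle \cite{Kiselman}, the infimum over $s$ of such a function is plurisubharmonic in $z$. Thus $u$ is plurisubharmonic.

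By \eqref{eq:convex}, $u(z)\le\mu(z,1)\le Q(z)$. Taking $r=2+|z|$ shows that $u\le\tau\log(2+|z|)^2+C$. Hence $u\le\check Q$.

We evaluate $u$ at $z=x(\zeta_0)$, where $r_0=|\zeta_0|\ge1$. For fixed $\theta$, the function
\[
\zeta\mapsto q(\zeta)-A(x(\zeta),e^{i\theta}\zeta)
\]
is holomorphic in $\mathbb D^*$, including at infinity. Its real part is nonnegative on $\T$ by \eqref{eq:convex}, and hence everywhere. So the maximum that defines $\mu(z,r_0)$ is attained at $\zeta_0$. Moreover
\[
\partial_\zeta\big(A(z,\zeta)+\tau\log\zeta\big)=(z-x(\zeta))\cdot y'(\zeta)
\]
vanishes at $\zeta_0$. Thus $\mu(z,\cdot)$ is touched from below at $r_0$ by a smooth function with zero derivative. By convexity $r_0$ is a minimum point, and
\[
u(x(\zeta_0))=2\Re q(\zeta_0)+\tau\log r_0^2 .
\]
For $r_0=1$ this equals $Q(x(\zeta_0))$, which proves the first claim.

Now let $\tau=1$. The function $\check Q\circ x-2\Re q-\log|\zeta|^2$ is subharmonic, bounded above, and zero on $\T$. So it is at most zero. It is at least zero because $u\le\check Q$. This proves the formula.

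Finally, suppose that $r_0>1$ and $z\in S$. Then $\mu(z,1)\le Q(z)=\mu(z,r_0)$, so $\mu(z,\cdot)$ is constant on $[1,r_0]$. The harmonic function $2\Re A(z,\zeta)+\log|\zeta|^2$ then has an interior maximum in the annulus $1<|\zeta|<r_0$, so it is constant. This is impossible, since it tends to infinity with $\zeta$.
\end{proof}

For a real tangent vector $\dot a$ at $a$, let $\dot x$, $\dot y$ and $\dot b$ be the corresponding derivatives of $x_a$, $y_a$ and $b(a)$.

\begin{lemma}\label{lem:immersion}
The map $Z(a)=x_a(1)$ is an injective immersion of $\C^d$. The map $\Psi(a,r)=x_a(r)$ is an immersion of $\Sigma\times[1,\infty)$.
\end{lemma}

\begin{proof}
For $a\ne a'$, the function $G=(x_a-x_{a'})\cdot(y_a-y_{a'})$ is holomorphic in $\mathbb D^*$ and smooth up to $\T$. On $\T$ we have $\Re G\ge c|x_a-x_{a'}|^2$, which is not identically zero. So $\Re G>0$ in $\mathbb D^*$, and by Hopf's lemma $G$ has no double zero on $\T$. If $Z(a)=Z(a')$, both factors of $G$ would vanish at $\zeta=1$. Hence $Z$ is injective.

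For $\dot a\ne0$ the same argument applies to $\dot x\cdot\dot y$, whose real part on $\T$ is $\frac12\operatorname{Hess}Q(\dot x,\dot x)$. It gives
\begin{equation}\label{eq:pos}
\dot x\ne0\quad\text{and}\quad\Re\,\dot x\cdot\dot y>0\qquad\text{for }1\le|\zeta|<\infty .
\end{equation}
In particular $Z$ is an immersion. By \eqref{eq:equiv}, the direction $ia$ gives the variations $i\zeta x'$ and $i\zeta y'$. So \eqref{eq:pos} also shows that
\begin{equation}\label{eq:neg}
\Re\,(\zeta^2x'\cdot y')<0\qquad\text{for }1\le|\zeta|<\infty .
\end{equation}

The function $\dot x\cdot(i\zeta y')-(i\zeta x')\cdot\dot y$ is holomorphic in $\mathbb D^*$. Its real part vanishes on $\T$, by the symmetry of the Hessian. So it is constant, equal to its value $-i(\dot a\cdot b+a\cdot\dot b)$ at infinity. This value is zero if $\dot a$ is tangent to $\Sigma$. For such $\dot a$ we therefore have
\[
\dot x\cdot y'=x'\cdot\dot y .
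\]

Suppose that $(\dot a,\dot r)$ is in the kernel of $d\Psi$ at $(a,r)$. Then $\dot x=-\dot r\,x'$ at $\zeta=r$, and at this point
\[
\dot x\cdot\dot y=-\dot r\,x'\cdot\dot y=-\dot r\,\dot x\cdot y'=\dot r^2\,x'\cdot y' .
\]
By \eqref{eq:pos} and \eqref{eq:neg}, this forces $\dot a=0$ and $\dot r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By Lemma \ref{lem:immersion}, $S'=Z(\{\tau\le1\})$ is a smoothly embedded closed ball with boundary $Z(\Sigma)$. Its complement is connected. By Lemma \ref{lem:leaves}, $S'\subset S$, and $\Psi$ maps $\Sigma\times(1,\infty)$ into $\C^d\setminus S$.

As a map into $\C^d\setminus S'$, it is a local diffeomorphism. It is also proper, because $\Psi(a,r)$ approaches $Z(\Sigma)$ as $r\to1$ and infinity as $r\to\infty$. So it is a covering map, and in particular it is onto. Hence $S=S'$.

In the variable $\xi=ra$ we have $\Psi=\xi+v(\xi)$, where $v$ is bounded and $|\nabla v|=\mathcal O(1/|\xi|)$. So a point near infinity has only one preimage, and the covering has one sheet. Since $\Psi(\cdot,1)=Z|_\Sigma$ is injective, $\Psi$ is a diffeomorphism of $\Sigma\times[1,\infty)$ onto the closed exterior of $S$.

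Put $z_e=x_{\varrho(e)e}$ for $e\in\mathbb S$. We have just proved (R2). Property (R1) follows from Lemma \ref{lem:discs} and \eqref{eq:equiv}, and (R3) from Lemma \ref{lem:leaves}.
\end{proof}

\end{document}
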